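\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\oH}{\overline{\mathcal{H}}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\R}{\mathsf{R}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bmu}{{\boldsymbol{\mu}}}
\newcommand{\bla}{{\boldsymbol{\lambda}}}
\newcommand{\zz}{\mathfrak{z}}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Higher genus GW theory of symmetric products]
{Higher genus Gromov-Witten theory of symmetric products\\ and the Givental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
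For every nonsingular projective variety $X$, we express the Gromov-Witten
classes of the orbifold $\Sym^n(X)$ in all genera in terms of those of $X$.
The formula defines a symmetric power of an arbitrary Cohomological Field
Theory (CohFT). Our main result is that symmetric powers commute with the
Givental group: an $\R$-matrix $\R(z)$ acts on cycles of length $k$ by
$\R(z/k)$. When $X$ is semisimple, we obtain the $\R$-matrix of $\Sym^n(X)$
in closed form. Without semisimplicity, we obtain a substitute for the
Givental-Teleman classification: two CohFTs are related by an $\R$-matrix in
all genera, up to numerical equivalence, exactly when all their symmetric
powers are related in genus $0$. As an application, Witten's $6$-spin class
is shown to be the symmetric square of the $3$-spin class.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

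\subsection{Symmetric products}
Let $X$ be a nonsingular variety over $\mathbb{C}$. The {\em symmetric product}
$$\Sym^n(X)=[X^n/S_n]$$
is an orbifold whose Gromov-Witten classes form a CohFT.

For $X=\mathbb{C}^2$ with its torus action, Pandharipande and Tseng \cite{PT}
determined this CohFT in every genus and matched it with the CohFTs of the
Hilbert scheme and of local curves. Their treatment of $\Sym^n(\mathbb{C}^2)$
uses two special properties. The theory is semisimple, so an $\R$-matrix
controls the higher genus classes. And $\mathbb{C}^2$ is a vector space, so
Riemann-Roch computes the $\R$-matrix at the orbifold point. We study here
an arbitrary nonsingular projective $X$, for which neither property is
available.

\subsection{Fock space formalism}\label{fock}
Let $\Bbbk$ be a commutative $\mathbb{Q}$-algebra. Let $\V$ be a free
$\mathbb{Z}/2$-graded $\Bbbk$-module of finite rank with an even, graded
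symmetric, perfect pairing $\eta$ and an even element $\one$. The Koszul sign
rule is in force throughout.

The {\em Fock space} $\cF(\V)$ is the free graded commutative algebra on
symbols
$$p_k(v)\,,\qquad k\geq 1\,,\quad v\in\V\,,$$
which are linear in $v$ and have the parity of $v$. For a partition $\mu$ with
$\ell$ parts and $v=v_1\otimes\cdots\otimes v_\ell$, we write
$$p_\mu(v)=\prod_j p_{\mu_j}(v_j)\,,\qquad \zz(\mu)=|\Aut(\mu)|\prod_j\mu_j\,.$$
The vectors with $|\mu|=n$ span the subspace $\cF^n(\V)$. Define a pairing on
$\cF^n(\V)$ by
\begin{equation}\label{pairing}
\eta^{[n]}\big(p_\mu(v),p_\nu(w)\big)=\delta_{\mu\nu}\prod_j\mu_j
\sum_{\sigma\in\Aut(\mu)}\eta^{\otimes\ell}(v,\sigma w)\,.
\end{equation}
The inverse bivector is
\begin{equation}\label{copairing}
\sum_{|\nu|=n}\frac{1}{\zz(\nu)}\,(p_\nu\otimes p_\nu)
\Big((\eta^{-1})^{\otimes\ell(\nu)}\Big)\,.
\end{equation}
Finally, for $w\in\V$, let
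$$\one^{[n]}=\frac{p_1(\one)^n}{n!}\,,\qquad
\widehat{w}=\frac{p_1(w)\,p_1(\one)^{n-1}}{(n-1)!}\,.$$
When $\V=H^*(X)$, the space $\cF^n(\V)$ is the Chen-Ruan cohomology of
$\Sym^n(X)$.

\subsection{Symmetric powers of CohFTs}
Let $\bmu=(\mu^1,\ldots,\mu^r)$ be partitions of $n$, with $2g-2+r>0$. Let
$\oH_g(\bmu)$ be the Harris-Mumford stack of degree $n$ admissible covers
$$D\rightarrow (C,x_1,\ldots,x_r)$$
of stable genus $g$ curves. The cover has profile $\mu^i$ over $x_i$ and is
\'etale over the other nonsingular points. The preimages $y_{ij}$ of $x_i$ are
labeled, and $D$ may be disconnected. There are source and target maps
$$\oM^\bullet\ \stackrel{s}{\longleftarrow}\ \oH_g(\bmu)\
\stackrel{t}{\longrightarrow}\ \oM_{g,r}\,,$$
where $\oM^\bullet$ parameterizes possibly disconnected stable curves marked
by the $y_{ij}$. For $\alpha\in H^*(\oM^\bullet)$, let
$$\HH_\bmu(\alpha)=\Big(\prod_{i,j}\mu^i_j\Big)\,
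t_*\big(s^*\alpha\cap[\oH_g(\bmu)]\big)\ \in H^*(\oM_{g,r})\,.$$

Let $\Omega$ be a CohFT with unit on $(\V,\eta,\one)$. We extend $\Omega$ to
$\oM^\bullet$ by taking the product over connected components. The
{\em symmetric power} of $\Omega$ is defined by
\begin{equation}\label{defsym}
(\Sym^n\Omega)_{g,r}\big(p_{\mu^1}(v^1),\ldots,p_{\mu^r}(v^r)\big)
=\HH_\bmu\big(\Omega(v^1\otimes\cdots\otimes v^r)\big)\,.
\end{equation}

\begin{thm}\label{geom}
The classes $\Sym^n\Omega$ form a CohFT with unit on
$(\cF^n(\V),\eta^{[n]},\one^{[n]})$. If $\Omega$ is the Gromov-Witten CohFT of
a nonsingular projective variety $X$, then $\Sym^n\Omega$ is the Gromov-Witten
CohFT of $\Sym^n(X)$.
\end{thm}

The description of a symmetric orbifold as a sum over covers comes from
physics \cite{Ban,DMVV}. For Frobenius algebras, it appears in the work of
Lehn-Sorger \cite{LS}, Fantechi-G\"ottsche \cite{FG}, and Kaufmann \cite{Kau}.
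The case of a point is due to Jarvis and Kimura \cite{JK}. The comparison of
virtual classes in Theorem \ref{geom} follows the methods of Behrend
\cite{Beh2} and Costello \cite{Cos}. Nesterov \cite{N1} has related
$\Sym^n(X)$ by wall-crossing to the product of $X$ with the universal curve.

\subsection{The Givental group}
The Givental group consists of the even series
$$\R(z)\in\mathrm{Id}+z\,\mathrm{End}(\V)[[z]]\,,\qquad
\R(z)\R^*(-z)=\mathrm{Id}\,.$$
It acts on CohFTs with unit. We write $\R.\Omega$ for the action, and
$\Omega^\tau$ for the shift of $\Omega$ by a formal even vector $\tau$. Both
are recalled in Section \ref{cohft}. Let $\R^{[n]}(z)$ be the restriction to
$\cF^n(\V)$ of the algebra automorphism
\begin{equation}\label{Rn}
p_k(v)\ \mapsto\ p_k\big(\R(z/k)\,v\big)\,.
\end{equation}
By \eqref{pairing}, $\R^{[n]}$ lies in the Givental group of $\cF^n(\V)$. Our
main result is the following.

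\begin{thm}\label{main}
For every CohFT with unit $\Omega$ and every $n\geq1$,
$$\Sym^n(\R.\Omega)=\R^{[n]}.\,\Sym^n\Omega\,,\qquad
\Sym^n(\Omega^\tau)=(\Sym^n\Omega)^{\widehat{\tau}}\,.$$
\end{thm}

No semisimplicity is assumed, and odd classes are allowed. Every identity
between Gromov-Witten theories which is expressed by shifts and $\R$-matrices
therefore passes to all symmetric products, in all genera. As an example, we
derive the holomorphic anomaly equation for the symmetric products of an
elliptic curve in Section \ref{ell}.

\subsection{Semisimple theories}
Let $\Bbbk$ be an algebraically closed field, and let $\Omega$ be semisimple.
By the Givental-Teleman classification \cite{Tel}, we have $\Omega=\R.\omega$
for a unique $\R$, where $\omega$ is the degree $0$ part of $\Omega$. Choose an
orthonormal basis $f_1,\ldots,f_N$ of $\V$ with
$$f_i\star f_j=\delta_{ij}\,c_i\,f_i\,.$$
Then $\cF(\V)$ is the tensor product of $N$ rings of symmetric functions. For
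an $N$-tuple of partitions $\bla=(\lambda^1,\ldots,\lambda^N)$, let
$$s_\bla=\prod_{i=1}^N\ \sum_{|\mu|=|\lambda^i|}
\frac{\chi^{\lambda^i}(\mu)}{\zz(\mu)}\prod_jp_{\mu_j}(f_i)\,,\qquad
c_\bla=\prod_{i=1}^N h(\lambda^i)\,c_i^{|\lambda^i|}\,.$$
Here, $\chi^\lambda$ is the irreducible character, and $h(\lambda)$ is the
product of the hook lengths.

\begin{thm}\label{ss}
The CohFT $\Sym^n\Omega$ is semisimple if and only if $\Omega$ is. In that
case, the vectors $s_\bla$ with $|\bla|=n$ are an orthonormal basis satisfying
$$s_\bla\star s_{\bla'}=\delta_{\bla\bla'}\,c_\bla\, s_\bla\,,$$
and the $\R$-matrix of $\Sym^n\Omega$ is
$$\R^{[n]}(z)\,s_\bla=\prod_{i=1}^N\ \sum_{|\mu|=|\lambda^i|}
\frac{\chi^{\lambda^i}(\mu)}{\zz(\mu)}\prod_j
p_{\mu_j}\big(\R(z/\mu_j)\,f_i\big)\,.$$
\end{thm}

By Theorem \ref{main}, the result may be applied after a shift. Suppose the
big quantum cohomology of $X$ is generically semisimple, as for toric varieties
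and Grassmannians. Then every Gromov-Witten class of $\Sym^n(X)$, with
arbitrary twisted insertions, is an explicit sum over stable graphs in the
$\R$-matrix of $X$ and the characters of the symmetric groups. For projective
space, the genus $0$ theory was studied by localization in \cite{Sil}.

For the equivariant theory of $\mathbb{C}^2$, we have $N=1$ and
$$\R(z)=\exp\Big(-\sum_{m>0}\frac{B_{2m}}{2m(2m-1)}
\big(t_1^{1-2m}+t_2^{1-2m}\big)z^{2m-1}\Big)\,.$$
Formula \eqref{Rn} is then exactly the diagonal matrix found in
\cite[Section 6.2]{PT}.

\subsection{Beyond semisimplicity}
Let $RH^*(\oM_{g,r})\subset H^*(\oM_{g,r})$ be the tautological ring. Two
CohFTs on the same $(\V,\eta,\one)$ are {\em numerically equivalent} if their
classes have the same integrals against all tautological classes.

A general CohFT is not determined by its genus $0$ part and an $\R$-matrix.
Such a statement does hold, numerically, once all symmetric powers are
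included.

\begin{thm}\label{genus0}
Let $\Omega$ and $\Omega'$ be CohFTs with unit on $(\V,\eta,\one)$, and let
$\R$ lie in the Givental group. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Omega'$ and $\R.\Omega$ are numerically equivalent in all genera.
\item[(ii)] For every $n$, the genus $0$ parts of $\Sym^n\Omega'$ and
$\R^{[n]}.\,\Sym^n\Omega$ are equal.
\end{enumerate}
\end{thm}

Condition (ii) involves only genus $0$ classes and sums over trees. The loops
in Givental's graph sum are thus accounted for by the twisted sectors of the
symmetric powers. The principle that higher genus invariants are encoded in
genus $0$ invariants of symmetric products is due to Costello \cite{Cos}.
Theorem \ref{genus0} extends his principle to abstract CohFTs and makes it
equivariant for the Givental group.

\subsection{Applications}
Tseng \cite{Ts} has asked whether orbifold Gromov-Witten classes are
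tautological. For symmetric products, the question reduces to $X$.

\begin{thm}\label{taut}
If all Gromov-Witten classes of $X$ are tautological in cohomology, then so
are all Gromov-Witten classes of $\Sym^n(X)$.
\end{thm}

The hypothesis holds for curves \cite{Jan} and for complete intersections in
projective space \cite{ABPZ}. See \cite{MR} for further cases.

Symmetric powers also link known CohFTs. Let $\mathsf{W}^{m}$ be the CohFT of
Witten's $m$-spin class, normalized as in \cite{PPZ}, with basis
$e_0,\ldots,e_{m-2}$. The state space of $\Sym^2\mathsf{W}^3$ has the basis
\begin{gather*}
\sigma_0=\tfrac12p_1(e_0)^2\,,\qquad \sigma_1=\tfrac12p_2(e_0)\,,\qquad
\sigma_2=p_1(e_0)p_1(e_1)\,,\\
\sigma_3=p_2(e_1)\,,\qquad \sigma_4=p_1(e_1)^2\,.
\end{gather*}

\begin{thm}\label{spin}
For all $g$ and all $a_1,\ldots,a_r\in\{0,\ldots,4\}$,
$$(\Sym^2\mathsf{W}^3)_{g,r}(\sigma_{a_1},\ldots,\sigma_{a_r})
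=4^{d}\ \mathsf{W}^6_{g,r}(e_{a_1},\ldots,e_{a_r})\,,\qquad
d=\frac{4(g-1)+\sum_i a_i}{6}\,.$$
Both sides vanish unless $d$ is an integer.
\end{thm}

\subsection{What is not proven}
Our results generalize the orbifold vertex of the tetrahedron of \cite{PT}.
We do not treat the Hilbert scheme vertex for a general surface, for which we
refer to \cite{N2}. We do not decide whether the hypothesis of Theorem
\ref{taut} always holds. Theorem \ref{genus0} is only numerical: it does not
detect classes orthogonal to the tautological ring.

\subsection{Plan of proof}
The Lie algebra of the Givental group acts by three terms, supported at the
markings, at an additional point, and at the nodes. In Section \ref{covers},
we compute the effect of $\HH_\bmu$ on classes of each type. The same
calculation gives the CohFT axioms. The virtual classes are compared in Section
\ref{maps}, and Theorems \ref{main} and \ref{ss} are proven in Section
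\ref{Rmat}. Theorems \ref{genus0} and \ref{taut} follow from a study of
connected covers in Section \ref{conn}. Witten's class is treated in Section
\ref{witten}.

\section{Cohomological field theory}\label{cohft}

\subsection{Definitions}
Cohomology is taken with coefficients in $\Bbbk$. Let
$$\jmath:B\rightarrow\oM_{g,r}$$
be the stack of stable curves with a distinguished node and an ordering of its
two branches. By normalizing the node, we identify $B$ with the disjoint union
of $\oM_{g-1,r+2}$ and the products
$\oM_{g_1,r_1+1}\times\oM_{g_2,r_2+1}$ over all ordered stable splittings of
the genus and the markings. Let $\psi',\psi''$ be the cotangent classes of the
branches. Let
$$\pi:\oM_{g,r+1}\rightarrow\oM_{g,r}$$
be the universal curve, and let $\psi_+$ be the cotangent class of the
additional point. The corresponding maps for disconnected curves are denoted
$$\widetilde{\jmath}:\widetilde{B}\rightarrow\oM^\bullet\,,\qquad
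\widetilde{\pi}:\oM^\bullet_+\rightarrow\oM^\bullet\,.$$

A {\em CohFT with unit} is a system of even $S_r$-equivariant linear maps
$\Omega_{g,r}:\V^{\otimes r}\rightarrow H^*(\oM_{g,r})$ satisfying
$$\jmath^*\Omega(v)=\Omega(v\otimes\eta^{-1})\,,\qquad
\Omega(v\otimes\one)=\pi^*\Omega(v)\,,\qquad
\Omega_{0,3}(v_1,v_2,\one)=\eta(v_1,v_2)\,.$$
The first two identities then also hold on $\oM^\bullet$. The quantum product
is defined by $\eta(v_1\star v_2,v_3)=\Omega_{0,3}(v_1,v_2,v_3)$.

\subsection{Infinitesimal actions}
We use the conventions of \cite[Section 1.3]{PT}. The CohFT $\R.\Omega$ is
obtained by first translating $\Omega$ by $z(\one-\R(z)\one)$, and then summing
over stable graphs with $\R(\psi)$ on the legs and
$$\frac{\eta^{-1}-\big(\R(\psi')\otimes\R(\psi'')\big)\eta^{-1}}{\psi'+\psi''}$$
on the edges. The result is a group action on CohFTs with unit
\cite[Section 2]{PPZ}.

Every $\R$ has the form $\exp(\A)$ with $\A(z)\in z\,\mathrm{End}(\V)[[z]]$ and
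$\A(z)+\A^*(-z)=0$. Let
$$E_\A(z,w)=\frac{\big(\A(z)\otimes\mathrm{Id}
+\mathrm{Id}\otimes\A(w)\big)\eta^{-1}}{z+w}\ \in\V^{\otimes2}[[z,w]]\,.$$
The part of the graph sum which is linear in $\A$ is
\begin{multline}\label{inf}
(\partial_\A\Omega)(v)=\sum_i\Omega(v_1,\ldots,\A(\psi_i)v_i,\ldots,v_r)\\
-\pi_*\Omega\big(v\otimes\psi_+\A(\psi_+)\one\big)
-\tfrac12\,\jmath_*\Omega\big(v\otimes E_\A(\psi',\psi'')\big)\,.
\end{multline}
The family $\Omega_\epsilon=\exp(\epsilon\A).\Omega$ is polynomial in
$\epsilon$ for each $(g,r)$ and satisfies
\begin{equation}\label{ode}
\frac{d}{d\epsilon}\Omega_\epsilon=\partial_\A\Omega_\epsilon\,.
\end{equation}
Equation \eqref{ode} determines the coefficients of $\Omega_\epsilon$
recursively from the constant term. A marking, an additional point, or a node
lies on exactly one connected component of a curve. By the Leibniz rule,
\eqref{inf} and \eqref{ode} therefore remain valid on $\oM^\bullet$, with
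$\widetilde\pi$ and $\widetilde\jmath$ in place of $\pi$ and $\jmath$.

Let $\tau$ be an even vector whose coordinates are formal variables. The
{\em shift} is
$$\Omega^\tau_{g,r}(v)=\sum_{m\geq0}\frac{1}{m!}\,
\pi_{m*}\,\Omega_{g,r+m}(v\otimes\tau^{\otimes m})\,,$$
where $\pi_m$ forgets $m$ points. It is again a CohFT with unit, and is
determined by
\begin{equation}\label{odeshift}
\frac{d}{d\epsilon}\Omega^{\epsilon\tau}(v)=\pi_*\Omega^{\epsilon\tau}(v\otimes\tau)\,.
\end{equation}

\section{Admissible covers}\label{covers}

\subsection{Local structure}
We will use two standard properties of $\oH=\oH_g(\bmu)$, see
\cite{ACV,HM,Moc}.
\begin{enumerate}
\item[(H1)] $\oH$ is a proper Deligne-Mumford stack. The deformation space of
$D\rightarrow C$ is obtained from that of the pointed curve $C$ by adjoining,
for each node $y\in D$, a root
$$\xi_y^{\,\nu_y}=\xi_x\,.$$
Here, $x$ is the image of $y$, $\nu_y$ is the local degree, and $\xi_x,\xi_y$
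are the smoothing parameters. In particular, $t$ is flat and quasi-finite, and
is \'etale over the locus of nonsingular curves. The normalization of $\oH$ is
the stack of labeled twisted stable maps to $BS_n$.
\item[(H2)] The log canonical bundle of $D$ is the pull-back of that of $C$.
Hence $D$ is stable, and
$$s^*\psi_{ij}=t^*\psi_i/\mu^i_j\,.$$
If $D$ is connected, then also $s^*\kappa_a=n\,t^*\kappa_a$.
\end{enumerate}

\subsection{Nodes}
Let $\nu$ be a partition of $n$ with $\ell$ parts. Let $\oH_\nu\rightarrow B$ be
the stack of admissible covers of the curve normalized at the distinguished
node, with labeled profile $\nu$ over both branches. The associated operator
$\HH_{\bmu,\nu,\nu}$ takes values in $H^*(B)$. Its numerical prefactor exceeds
that of $\HH_\bmu$ by the factor $\prod_a\nu_a^2$.

Let $G_\nu$ be the map which glues the $\ell$ pairs of equally labeled points
on the source. For $1\leq a\leq\ell$, let $G_{\nu,a}$ be the lift of $G_\nu$ to
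$\widetilde B$ which distinguishes the $a$-th new node.

\begin{lem}\label{nodes}
For $\alpha\in H^*(\oM^\bullet)$ and $\gamma\in H^*(\widetilde B)$,
\begin{eqnarray}
\jmath^*\HH_\bmu(\alpha)&=&\sum_{|\nu|=n}\frac{1}{\zz(\nu)}\,
\HH_{\bmu,\nu,\nu}(G_\nu^*\alpha)\,,\label{pull}\\
\HH_\bmu(\widetilde\jmath_*\gamma)&=&\jmath_*\sum_{|\nu|=n}\frac{1}{\zz(\nu)}
\sum_{a=1}^{\ell(\nu)}\frac{1}{\nu_a}\,
\HH_{\bmu,\nu,\nu}(G_{\nu,a}^*\gamma)\,.\label{push}
\end{eqnarray}
\end{lem}

\begin{proof}
The fiber product $\oH\times_{\oM_{g,r}}B$ parameterizes covers with a
distinguished node $x\in C$ with ordered branches. Locally, it is the Cartier
divisor $\xi_x=0$. At a general point, $x$ is the only node of $C$. If the
profile over $x$ is $\nu$, then by (H1) the multiplicity of the divisor is
$$\dim\ \mathbb{C}[\xi_1,\ldots,\xi_\ell]/(\xi_1^{\nu_1},\ldots,\xi_\ell^{\nu_\ell})
=\prod_b\nu_b\,.$$
Gluing maps $\oH_\nu$ onto the corresponding reduced components. The degree is
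$|\Aut(\nu)|$, the number of labelings of the nodes over $x$. So
$\jmath^![\oH]$ is the push-forward of
$$\sum_\nu\frac{\prod_b\nu_b}{|\Aut(\nu)|}\,[\oH_\nu]
=\sum_\nu\frac{\prod_b\nu_b^2}{\zz(\nu)}\,[\oH_\nu]\,,$$
which proves \eqref{pull}.

The fiber product $\oH\times_{\oM^\bullet}\widetilde B$ parameterizes covers
with a distinguished node $y\in D$ with ordered branches. Locally, it is defined
by $\xi_y=0$, and $\xi_y$ is not a zero divisor by (H1). If $y$ is the $a$-th
node over $x$, the multiplicity is
$$\dim\ \mathbb{C}[\xi_1,\ldots,\xi_\ell]/
(\xi_a,\xi_1^{\nu_1},\ldots,\xi_\ell^{\nu_\ell})=\frac{1}{\nu_a}\prod_b\nu_b\,.$$
The disjoint union of $\ell$ copies of $\oH_\nu$, indexed by $a$, maps onto the
reduced components of profile $\nu$ with degree $|\Aut(\nu)|$. Equation
\eqref{push} follows by base change and the projection formula.
\end{proof}

\subsection{An additional point}
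Consider $\oH^+=\oH_g(\bmu,(1^n))$. The source curve has $n$ new markings. Let
$\varphi$ be the map to $\oM^\bullet_+$ which forgets all of them except the
first.

\begin{lem}\label{point}
For $\alpha\in H^*(\oM^\bullet)$, $\gamma\in H^*(\oM^\bullet_+)$, and $a\geq0$,
\begin{eqnarray}
\HH_{\bmu,(1^n)}(\varphi^*\widetilde\pi^*\alpha)&=&n!\ \pi^*\HH_\bmu(\alpha)\,,
\label{unit}\\
\pi_*\big(\psi_+^a\,\HH_{\bmu,(1^n)}(\varphi^*\gamma)\big)&=&
(n-1)!\ \HH_\bmu\big(\widetilde\pi_*(\psi_+^a\gamma)\big)\,.\label{forget}
\end{eqnarray}
\end{lem}

\begin{proof}
Let $\mathcal{D}=\oH\times_{\oM^\bullet}\oM^\bullet_+$ be the universal source
curve, with projection $s_+$ to $\oM^\bullet_+$. The universal cover defines a
map $t_+:\mathcal{D}\rightarrow\oM_{g,r+1}$.

Over nonsingular curves, dropping the last $n-1$ labels gives a finite \'etale
map of degree $(n-1)!$ from a dense open substack of $\oH^+$ onto a dense open
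substack of $\mathcal{D}$. This map commutes with the maps to $\oM^\bullet_+$
and to $\oM_{g,r+1}$. Resolve it by a proper birational modification of
$\oH^+$. The commutativity persists on the coarse spaces, since they are
separated. Therefore,
$$\HH_{\bmu,(1^n)}(\varphi^*\gamma)=(n-1)!\,\Big(\prod_{i,j}\mu^i_j\Big)\,
t_{+*}\big(s_+^*\gamma\cap[\mathcal{D}]\big)\,.$$
The map $\mathcal{D}\rightarrow\oH\times_{\oM_{g,r}}\oM_{g,r+1}$ is finite of
degree $n$, which gives \eqref{unit}. On a universal curve, $\psi_+$ is the
class of the log canonical bundle, so $s_+^*\psi_+=t_+^*\psi_+$ by (H2).
Equation \eqref{forget} now follows by flat base change along $\widetilde\pi$.
\end{proof}

\subsection{Axioms}
\begin{prop}\label{axioms}
$\Sym^n\Omega$ is a CohFT with unit. Quantum multiplication by $\widehat w$ is
the restriction to $\cF^n(\V)$ of the derivation
\begin{equation}\label{mult}
p_k(v)\ \mapsto\ k\,p_k(w\star v)\,.
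\end{equation}
\end{prop}

\begin{proof}
By relabeling the markings, we see that \eqref{defsym} is well-defined on Fock
space and is $S_r$-equivariant. We have
$$G_\nu^*\,\Omega(v)=\Omega\big(v\otimes(\eta^{-1})^{\otimes\ell(\nu)}\big)\,,$$
so the gluing axiom follows from \eqref{pull} and \eqref{copairing}. Equation
\eqref{unit} is the pull-back axiom for $\one^{[n]}$.

We now evaluate $(\Sym^n\Omega)_{0,3}(\widehat w,p_\mu(v),p_\nu(v'))$. A cover
of $\mathbb{P}^1$ branched over only two points is a disjoint union of cyclic
covers. Hence $\mu=\nu$, and the components match the two sets of labels by an
element $\sigma\in\Aut(\mu)$. For each $\sigma$, there is a single cover, with
$\prod_j\mu_j$ automorphisms. Among the $n!$ labelings of the unramified fiber,
exactly $\mu_j\,(n-1)!$ place the insertion $w$ on the $j$-th component. That
component contributes $\eta(w\star v_j,(\sigma v')_j)$, and each other component
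$i$ contributes $\eta(v_i,(\sigma v')_i)$. Including the prefactor
$\prod_j\mu_j^2$ and comparing with \eqref{pairing}, we obtain \eqref{mult}.
Since $\widehat{\one}=n\,\one^{[n]}$, the case $w=\one$ is the remaining axiom.
\end{proof}

\section{Stable maps to $\Sym^n(X)$}\label{maps}

\subsection{The state space}
Let $X$ be nonsingular and projective, let $\Bbbk$ be its Novikov ring, and let
$\Omega^X$ be its Gromov-Witten CohFT on $\V=H^*(X)$.

The inertia stack of $\Sym^n(X)$ has a piece $[X^{\ell(\mu)}/Z_\mu]$ for each
partition $\mu$ of $n$. Here, $Z_\mu$ is the centralizer of a permutation of
type $\mu$, and has order $\zz(\mu)$. The map
$$p_\mu(v)\ \mapsto\ \Big(\prod_j\mu_j\Big)\sum_{\sigma\in\Aut(\mu)}\sigma v$$
identifies $\cF^n(\V)$ with the cohomology of the inertia stack, and identifies
\eqref{pairing} with the orbifold Poincar\'e pairing.

A map from a twisted curve to $\Sym^n(X)$ is the same as an \'etale cover of
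degree $n$ together with a map $f:D\rightarrow X$ from the coarse space of the
cover. Its curve class is $\beta=f_*[D]$. Let $\mathcal{K}_\beta$ be the stack
of twisted stable maps \cite{AGV,AV} of genus $g$, class $\beta$, and sectors
$\bmu$, together with a labeling of the points $y_{ij}\in D$. We do not choose
sections of the marked gerbes. The labelings form a torsor under
$\prod_i\Aut(\mu^i)$. So the Gromov-Witten class with insertions
$p_{\mu^i}(v^i)$ is the push-forward to $\oM_{g,r}$ of
$$\Big(\prod_{i,j}\mu^i_j\Big)\sum_\beta Q^\beta\
\mathrm{ev}^*(v)\cap[\mathcal{K}_\beta]^{vir}\,,$$
where $v=v^1\otimes\cdots\otimes v^r$ and $\mathrm{ev}$ is evaluation at the
$y_{ij}$.

The map $f$ need not be stable: a bubble on one sheet of the cover forces
bubbles on the other sheets. We show next that the extra bubbles do not affect
the push-forward.

\subsection{Weighted curves}
Fix an ample class on $X$, and let $d$ be the degree of $\beta$. Following
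\cite{Cos}, a {\em weighting} of a prestable curve assigns nonnegative integers
with sum $d$ to the irreducible components. In families, the weights add when
nodes are smoothed. We call a component {\em unstable} if it is a copy of
$\mathbb{P}^1$ with at most two special points.

Let $\mathfrak{M}$ be the stack of weighted, possibly disconnected, prestable
curves marked by the $y_{ij}$ in which every unstable component has positive
weight. We require the genus and the number of markings of each connected
component to be in the stable range. Then $\mathfrak{M}$ is a nonsingular Artin
stack, and the stabilization map $\mathfrak{M}\rightarrow\oM^\bullet$ is flat
\cite[Proposition 3]{Beh1}.

Let $\mathfrak{H}$ be the stack of the following data:
\begin{enumerate}
\item[$\bullet$] a prestable twisted curve of genus $g$, with coarse space $C$,
and a representable map to $BS_n$ with sectors $\bmu$,
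\item[$\bullet$] a labeling and a weighting of the associated cover
$D\rightarrow C$, such that every unstable component of $C$ lies under a
component of positive weight.
\end{enumerate}
The stack $\mathfrak{H}$ is of finite type and is \'etale over the stack of
twisted curves. It is therefore nonsingular, and the locus where $C$ is
nonsingular is dense.

Contracting unstable components of $D$ of weight $0$, until none remain, gives
a map $c:D\rightarrow D'$ and a morphism
$\mathfrak{H}\rightarrow\mathfrak{M}$. Stabilizing the map to $BS_n$ gives a
morphism $\mathfrak{H}\rightarrow\oH$, see \cite[Section 9]{AV}. A component of
$D$ is unstable exactly when its image in $C$ is. Hence both constructions
induce the stabilization of $D$, and we obtain
$$\rho:\mathfrak{H}\rightarrow\mathfrak{P}=\oH\times_{\oM^\bullet}\mathfrak{M}\,.$$

\begin{lem}\label{birat}
The morphism $\rho$ is of Deligne-Mumford type, proper, and birational.
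\end{lem}

\begin{proof}
Since $\mathfrak{P}\rightarrow\oH$ is flat, the preimage of the locus of
nonsingular covers is dense in $\mathfrak{P}$. Over that locus, the nodes of
$D'$ can be smoothed while keeping the stabilization fixed. So the open
substack where $D'$ is nonsingular is dense. Its preimage is the locus in
$\mathfrak{H}$ where $C$ is nonsingular, and there $\rho$ is an isomorphism.

Given a geometric point of $\mathfrak{H}$, choose an embedding
$D'\subset\mathbb{P}^m$. The composition
$D\rightarrow D'\subset\mathbb{P}^m$ defines a twisted map to
$\Sym^n(\mathbb{P}^m)$. The map is stable, because $c$ contracts no component
of positive weight. An automorphism which acts trivially on $D'$ preserves this
stable map. So the relative automorphism groups of $\rho$ are finite.

For properness, we apply the valuative criterion with the generic point in the
dense locus of nonsingular curves. Let $T$ be the spectrum of a discrete
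valuation ring. Suppose we have a $T$-point of $\mathfrak{P}$ whose generic
fiber is a nonsingular cover. Embed $D'\subset\mathbb{P}^m\times T$. The generic
fiber defines a twisted stable map to $\Sym^n(\mathbb{P}^m)$. By \cite{AV},
after a finite base change, the map extends uniquely over $T$. Let
$D\rightarrow C$ be the resulting cover. By flatness,
$D\rightarrow\mathbb{P}^m\times T$ factors through a map $c:D\rightarrow D'$.

The map $c$ is a birational morphism of pointed prestable models of a
nonsingular curve. Its nontrivial fibers are therefore trees of rational
curves, each with at most two points of attachment and markings in total. Give
the contracted components weight $0$, and give the others the weights of their
images. Then $c$ is the contraction used to define $\rho$.

It remains to check the weight condition. Over an unstable component of $C$,
some component $Z\subset D$ is not contracted by $c$, by the stability of the
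twisted map. Since $Z$ is unstable, so is $c(Z)\subset D'$. Hence $Z$ has
positive weight, and we have constructed a lift to $\mathfrak{H}$. Its image in
$\oH$ is the given one since $\oH$ is separated. Conversely, every lift defines
a stable extension of the same generic map to $\Sym^n(\mathbb{P}^m)$, and its
weights are determined by those of $D'$. So the lift is unique up to unique
isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{geom}}
The first claim is Proposition \ref{axioms}. For the second, let
$\oM^\bullet(X,\beta)\rightarrow\mathfrak{M}$ be the stack of stable maps with
possibly disconnected domains, weighted by degree. Let
$$\mathcal{P}_\beta=\oH\times_{\oM^\bullet}\oM^\bullet(X,\beta)
=\mathfrak{P}\times_{\mathfrak{M}}\oM^\bullet(X,\beta)\,.$$
A map $D\rightarrow X$ whose degrees are the given weights factors uniquely
through $c:D\rightarrow D'$. The weight condition on $\mathfrak{H}$ is then the
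stability of the corresponding map to $\Sym^n(X)$. We thus have a Cartesian
square
$$\begin{array}{ccc}
\mathcal{K}_\beta&\stackrel{\rho'}{\longrightarrow}&\mathcal{P}_\beta\\
\downarrow&&\downarrow\\
\mathfrak{H}&\stackrel{\rho}{\longrightarrow}&\ \mathfrak{P}\,.
\end{array}$$

The pull-back of the tangent bundle of $\Sym^n(X)$ to the twisted curve is the
push-forward of $f^*T_X$ from the \'etale cover. So the obstruction theory of
$\mathcal{K}_\beta$ relative to $\mathfrak{H}$ is given by $R\Gamma(D,f^*T_X)$.
Since $Rc_*\mathcal{O}_D=\mathcal{O}_{D'}$, it is pulled back from the
obstruction theory of $\oM^\bullet(X,\beta)$ relative to $\mathfrak{M}$.

Let $[\mathcal{P}_\beta]^{vir}$ be the virtual pull-back of $[\mathfrak{P}]$. By
Lemma \ref{birat} and Costello's push-forward formula
\cite[Theorem 5.0.1]{Cos}, in the corrected form of \cite{HW},
$$\rho'_*[\mathcal{K}_\beta]^{vir}=[\mathcal{P}_\beta]^{vir}\,.$$
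By (H1), $\oH$ is a local complete intersection, so $s$ has a refined Gysin map.
Flatness of the stabilization gives $[\mathfrak{P}]=s^![\mathfrak{M}]$. Since
virtual pull-backs commute with Gysin maps \cite{Man},
$$[\mathcal{P}_\beta]^{vir}=s^![\oM^\bullet(X,\beta)]^{vir}\,.$$
The evaluation maps factor through $\oM^\bullet(X,\beta)$. Hence the
push-forward to $\oH$ of
$\sum_\beta Q^\beta\,\mathrm{ev}^*(v)\cap[\mathcal{K}_\beta]^{vir}$ is
$s^*\Omega^X(v)\cap[\oH]$. After applying $t_*$, we obtain \eqref{defsym}. \qed

\section{The $\R$-matrix for $\Sym^n(X)$}\label{Rmat}

\subsection{The infinitesimal identity}
Let $\A$ be as in Section \ref{cohft}, and let $\A^{[n]}(z)$ be the restriction
to $\cF^n(\V)$ of the derivation
$$p_k(v)\ \mapsto\ p_k\big(\A(z/k)\,v\big)\,.$$
Then $\exp(\A)^{[n]}=\exp(\A^{[n]})$.

\begin{prop}\label{infprop}
Let $\Omega$ be a CohFT with unit, let $v=v^1\otimes\cdots\otimes v^r$, and let
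$P=p_{\mu^1}(v^1)\otimes\cdots\otimes p_{\mu^r}(v^r)$. Then
$$\HH_\bmu\big((\partial_\A\Omega)(v)\big)
=\big(\partial_{\A^{[n]}}\Sym^n\Omega\big)(P)\,.$$
\end{prop}

\begin{proof}
We match the three terms of \eqref{inf} separately.

\smallskip
\noindent{\em Markings.} By (H2), the operator $\A(\psi_{ij})$ pulls back to
$\A(t^*\psi_i/\mu^i_j)$. After summing over $j$, the projection formula gives
the insertion $\A^{[n]}(\psi_i)\,p_{\mu^i}(v^i)$ at the $i$-th marking.

\smallskip
\noindent{\em The additional point.} Apply \eqref{forget} to
$\gamma=\Omega(v\otimes w)$. By the unit axiom, $\varphi^*\gamma$ is the class
with the insertions $w,\one,\ldots,\one$ at the $n$ new markings. We obtain
\begin{equation}\label{extra}
\HH_\bmu\Big(\widetilde\pi_*\big(\psi_+^a\,\Omega(v\otimes w)\big)\Big)
=\pi_*\Big(\psi_+^a\,(\Sym^n\Omega)(P\otimes\widehat w)\Big)\,.
\end{equation}
Since $\A^{[n]}(z)\one^{[n]}=\widehat{\A(z)\one}$, the second terms agree.

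\smallskip
\noindent{\em Nodes.} Apply \eqref{push} to
$\gamma=\Omega(v\otimes E_\A(\psi',\psi''))$. By the gluing axiom,
$G_{\nu,a}^*\gamma$ has the insertion $\eta^{-1}$ at every pair of new markings
other than the $a$-th. By (H2), the insertion at the $a$-th pair pulls back to
$E_\A(\psi'/\nu_a,\psi''/\nu_a)$, where $\psi'$ and $\psi''$ now denote the
classes on $B$. Therefore,
$$\HH_\bmu(\widetilde\jmath_*\gamma)
=\jmath_*(\Sym^n\Omega)\big(P\otimes F(\psi',\psi'')\big)\,,$$
where
$$F(z,w)=\sum_{|\nu|=n}\frac{1}{\zz(\nu)}\sum_a(p_\nu\otimes p_\nu)
\Big(\eta^{-1}\otimes\cdots\otimes
\frac{1}{\nu_a}E_\A\Big(\frac{z}{\nu_a},\frac{w}{\nu_a}\Big)
\otimes\cdots\otimes\eta^{-1}\Big)\,.$$
The intersection multiplicity $1/\nu_a$ cancels against the rescaling of the
denominator of $E_\A$:
$$\frac1kE_\A\Big(\frac zk,\frac wk\Big)
=\frac{\big(\A(z/k)\otimes\mathrm{Id}+\mathrm{Id}\otimes\A(w/k)\big)\eta^{-1}}{z+w}\,.$$
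By \eqref{copairing} and the Leibniz rule, $F=E_{\A^{[n]}}$. So the third terms
agree.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Write $\R=\exp(\A)$, and let $\Omega_\epsilon=\exp(\epsilon\A).\Omega$, a CohFT
with unit over $\Bbbk[\epsilon]$. By the disconnected form of \eqref{ode} and
Proposition \ref{infprop},
$$\frac{d}{d\epsilon}\Sym^n\Omega_\epsilon
=\partial_{\A^{[n]}}\Sym^n\Omega_\epsilon\,.$$
The family $\exp(\epsilon\A^{[n]}).\,\Sym^n\Omega$ satisfies the same equation
and has the same constant term. The two families are therefore equal. Setting
$\epsilon=1$ gives the first identity.

For the second, apply \eqref{extra} to $\Omega^{\epsilon\tau}$ with $a=0$ and
$w=\tau$. We find that $\Sym^n(\Omega^{\epsilon\tau})$ satisfies equation
\eqref{odeshift} for the vector $\widehat\tau$. \qed

\subsection{Proof of Theorem \ref{ss}}
If $\Omega$ is not semisimple, there is a nonzero nilpotent $w\in\V$ of pure
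parity. By \eqref{mult}, the nonzero vector $\widehat w$ is also nilpotent. So
$\Sym^n\Omega$ is not semisimple.

Suppose $\Omega=\R.\omega$ is semisimple. By Theorem \ref{main},
$$\Sym^n\Omega=\R^{[n]}.\,\Sym^n\omega\,.$$
Since $t$ is quasi-finite, the classes $\Sym^n\omega$ have degree $0$. It
remains to compute them.

On a connected curve of genus $h$ with $m\geq1$ markings, $\omega$ takes the
value $c_i^{2h-2+m}$ if every insertion is $f_i$, and vanishes on the other
monomials in the basis. Take insertions in $\Sym^n\omega$ which are monomials
in the $p_k(f_i)$. A contributing cover splits into $N$ covers, with the $i$-th
carrying only the insertion $f_i$. The calculation therefore factors over $i$,
and we may assume $N=1$.

The Euler characteristic of the punctured cover is $-n(2g-2+r)$, so $\omega$
contributes $c_1^{\,n(2g-2+r)}$. The degree of $t$ is
$\prod_i|\Aut(\mu^i)|$ times the disconnected Hurwitz number. By the character
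formula for Hurwitz numbers,
$$\HH_\bmu(1)=\prod_i\zz(\mu^i)\sum_{|\lambda|=n}h(\lambda)^{2g-2}
\prod_i\frac{h(\lambda)\chi^\lambda(\mu^i)}{\zz(\mu^i)}
=\sum_{|\lambda|=n}h(\lambda)^{2g-2+r}\prod_i\chi^\lambda(\mu^i)\,.$$
The pairing \eqref{pairing} is the Hall inner product. The Schur functions are
orthonormal, and $\chi^\lambda(\mu)$ is the pairing of $s_\lambda$ with $p_\mu$.
Returning to arbitrary $N$, we conclude
$$(\Sym^n\omega)_{g,r}(u_1,\ldots,u_r)
=\sum_{|\bla|=n}c_\bla^{\,2g-2+r}\prod_{i=1}^r\eta^{[n]}(s_\bla,u_i)\,.$$
This is the semisimple theory stated in the Theorem. By uniqueness in the
Givental-Teleman classification, $\R^{[n]}$ is the $\R$-matrix of
$\Sym^n\Omega$. \qed

\subsection{Elliptic curves}\label{ell}
Let $X$ be an elliptic curve. The theory is not semisimple. Oberdieck and
Pixton \cite[Theorems 2 and 3]{OP} proved that the classes $\Omega^X$ have
coefficients in the ring $\mathbb{Q}[C_2,C_4,C_6]$ of quasimodular forms, where
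$$C_2=-\frac{1}{24}+\sum_{m\geq1}\sum_{k|m}k\,Q^m\,,$$
and that they satisfy a holomorphic anomaly equation. In the notation of
\eqref{inf}, their equation is
$$\frac{d}{dC_2}\,\Omega^X=\partial_\A\Omega^X\,,\qquad
\A(z)\,v=-2z\Big(\int_Xv\Big)\one\,.$$
By Theorem \ref{geom}, all Gromov-Witten classes of $\Sym^n(X)$ are
quasimodular. By the Leibniz rule and Proposition \ref{infprop},
$$\frac{d}{dC_2}\,\Omega^{\Sym^n(X)}=\partial_{\A^{[n]}}\Omega^{\Sym^n(X)}\,,$$
where $\A^{[n]}(z)$ is the derivation
$$p_k(v)\ \mapsto\ -\frac{2z}{k}\Big(\int_Xv\Big)\,p_k(\one)\,.$$

\section{Reduction to genus $0$}\label{conn}

\subsection{Connected covers}
We assume $r\geq1$ here, so that every connected component of a cover is marked.
Let $\oH^\circ_g(\bmu)\subset\oH_g(\bmu)$ be the open and closed substack of
connected covers. For a tautological class $\theta$ on the moduli space of the
source curves, let
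$$\CC_\theta(\Omega;g,\bmu,v)
=t_*\big(s^*(\theta\cdot\Omega(v))\cap[\oH^\circ_g(\bmu)]\big)\,.$$

Fix a distribution of the labels $y_{ij}$ among the connected components of
$D$. The corresponding open and closed substack of $\oH_g(\bmu)$ is a fiber
product over $\oM_{g,r}$ of stacks of connected covers. Since the target maps
are flat, we have the following {\em product rule}: the push-forward of a
product of classes, one from each component of the cover, is the product of the
separate push-forwards.

In particular, up to the prefactor $\prod\mu^i_j$, the class \eqref{defsym} is
$\CC_1(\Omega;g,\bmu,v)$ plus a sum of products of classes $\CC_1$ for covers
of degree less than $n$. By induction on $n$, the genus $g$ classes of
$\Sym^1\Omega,\ldots,\Sym^n\Omega$ and the genus $g$ classes $\CC_1$ for covers
of degree at most $n$ determine each other.

\begin{lem}\label{reduce}
Every class $\CC_\theta(\Omega;g,\bmu,v)$ is obtained from classes
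$\CC_1(\Omega;g',\bmu',v')$ with $g'\leq g$ by linear combinations, products,
multiplication by tautological classes, and push-forward along gluing maps.
The formula can be chosen independently of $\Omega$.
\end{lem}

\begin{proof}
We use induction on the cohomological degree of $\theta$. A tautological class
of positive degree is a linear combination of classes
$$\psi_{ij}\,\theta'\,,\qquad \kappa_a\,\theta'\,,\qquad
\widetilde\jmath_*\theta'\,,$$
where $\theta'$ is tautological of lower degree. In the first two cases, we
apply (H2) and the projection formula.

In the third case,
$\theta\cdot\Omega(v)=\widetilde\jmath_*(\theta'\cdot\Omega(v\otimes\eta^{-1}))$,
and we apply \eqref{push}. Decompose $\oH_\nu$ according to the distribution of
the labels among the connected components. By Riemann-Hurwitz, the distribution
determines the genus of each component, so each piece maps to a single
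component of $\widetilde B$. On each piece, $G_{\nu,a}^*\theta'$ is a sum of
products of tautological classes on the connected components of the source
\cite[Appendix A]{GP}. Every factor has degree less than $\deg\theta$. The
pull-back of $\Omega(v\otimes\eta^{-1})$ is also a sum of products, by the
gluing axiom. The product rule and the inductive hypothesis now apply.
\end{proof}

For the trivial CohFT $\Omega=1$ of rank $1$, the classes $\CC_1$ are numbers.
The Lemma then shows that $t_*s^*$ preserves tautological classes, a fact known
from the work of Schmitt-van Zelm \cite{SvZ} and Lian \cite{Lian}.

\subsection{Proof of Theorem \ref{taut}}
For $r\geq1$, the result follows from Theorem \ref{geom}, the product rule, and
the preceding remark. For $r=0$, we use the identity
$$(2g-2)\,\Omega_{g,0}=\pi_*\big(\psi_+\,\Omega_{g,1}(\one)\big)\,,$$
valid for every CohFT with unit. \qed

\subsection{Proof of Theorem \ref{genus0}}
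By Theorem \ref{main}, we may replace $\Omega$ by $\R.\Omega$ and assume
$\R=\mathrm{Id}$.

Assume (i). We prove $(\Sym^n\Omega)_{0,r}=(\Sym^n\Omega')_{0,r}$ by induction
on $n$, and for fixed $n$ by induction on $r$. The cohomology of $\oM_{0,r}$ in
positive degree is spanned by boundary strata. By Poincar\'e duality, a class is
determined by its integral and its pull-back to $B$. The pull-backs agree by
the gluing axiom and the induction on $r$. The contributions of disconnected
covers to the integrals agree by the product rule and the induction on $n$.
Up to the prefactor, the contribution of connected covers is
$$\int\Omega(v)\cdot s_*[\oH^\circ_0(\bmu)]\,.$$
The class $s_*[\oH^\circ_0(\bmu)]$ is tautological by a result of Faber and
Pandharipande \cite[Proposition 1]{FP}. So the connected contributions agree by
(i).

Assume (ii). Then $\Omega$ and $\Omega'$ have the same classes $\CC_1$ over
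targets of genus $0$. By Lemma \ref{reduce}, they have the same classes
$\CC_\theta$ over targets of genus $0$.

Fix $(h,m)$ in the stable range and $\theta\in RH^*(\oM_{h,m})$. For large $n$,
a general curve of genus $h$ admits a simply branched map of degree $n$ to
$\mathbb{P}^1$. Let $\bmu$ consist of $m$ copies of $(1^n)$, followed by
$2h-2+2n$ copies of $(2,1^{n-2})$. Let $\phi$ be the map which forgets all the
markings of the source other than $y_{11},\ldots,y_{m1}$. The composition
$$\phi\, s:\oH^\circ_0(\bmu)\rightarrow\oM_{h,m}$$
is surjective. Let $e$ be the difference of the dimensions, and let $L$ be an
ample class on $\oM_{0,r}$. Since $t$ is proper and quasi-finite, $t^*L$ is
ample. Hence
$$(\phi s)_*\big(t^*L^e\cap[\oH^\circ_0(\bmu)]\big)=b\,[\oM_{h,m}]$$
for a rational number $b>0$. Insert $v_1,\ldots,v_m$ at $y_{11},\ldots,y_{m1}$
and $\one$ at the other markings. By the unit axiom and the projection formula,
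$$b\int_{\oM_{h,m}}\theta\cdot\Omega_{h,m}(v_1,\ldots,v_m)
=\int_{\oM_{0,r}}L^e\cdot
\CC_{\phi^*\theta}\big(\Omega;0,\bmu,v_1\otimes\cdots\otimes v_m
\otimes\one\otimes\cdots\otimes\one\big)\,.$$
The right side is the same for $\Omega$ and $\Omega'$, which proves (i). \qed

\section{Witten's class}\label{witten}

\subsection{Characterization}
The CohFT $\mathsf{W}^m$ has unit $e_0$ and pairing
$\eta(e_a,e_b)=\delta_{a+b,m-2}$. The class
$\mathsf{W}^m_{g,r}(e_{a_1},\ldots,e_{a_r})$ has complex degree
\begin{equation}\label{degree}
\frac{(m-2)(g-1)+\sum_ia_i}{m}\,.
\end{equation}
In genus $0$, it is determined by the CohFT axioms, the degree formula, and the
initial conditions
\begin{equation}\label{initial}
\mathsf{W}^m_{0,3}(e_a,e_b,e_c)=\delta_{a+b+c,m-2}\,,\qquad
\int_{\oM_{0,4}}\mathsf{W}^m_{0,4}(e_1,e_1,e_{m-2},e_{m-2})=\frac1m\,.
\end{equation}
Moreover, $\mathsf{W}^m$ is the only CohFT with unit which extends its genus $0$
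part and is of pure degree \eqref{degree}. Both statements can be found in
\cite[Section 0]{PPZ}.

\subsection{Proof of Theorem \ref{spin}}
Multiplying the degree $d$ part of a CohFT by $4^{-d}$ preserves the axioms. It
therefore suffices to verify \eqref{degree} and \eqref{initial}, with $m=6$, for
$4^{-d}\,\Sym^2\mathsf{W}^3$.

Consider a double cover of a genus $g$ curve with $b$ branch points. The sum of
$h-1$ over the connected components of the source, where $h$ is the genus of the
component, is $2(g-1)+b/2$. By \eqref{degree} for $m=3$, the degree of a class
of $\Sym^2\mathsf{W}^3$ is $\frac23(g-1)$ plus a contribution from each
insertion. The insertion $p_1(e_a)p_1(e_{a'})$ contributes $\frac{a+a'}{3}$, and
$p_2(e_a)$ contributes $\frac a3+\frac16$. So $\sigma_a$ contributes
$\frac a6$, as required.

The unit is $\sigma_0$, and \eqref{pairing} gives
$\eta^{[2]}(\sigma_a,\sigma_b)=\delta_{a+b,4}$. The only $3$-point class of
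degree $0$ without a unit insertion has insertions
$\sigma_1,\sigma_1,\sigma_2$. There is a single labeled cover, without
automorphisms. Hence
$$(\Sym^2\mathsf{W}^3)_{0,3}(\sigma_1,\sigma_1,\sigma_2)
=\tfrac14\cdot4\cdot\mathsf{W}^3_{0,4}(e_0,e_0,e_0,e_1)=1\,.$$

For the insertions $\sigma_1,\sigma_1,\sigma_4,\sigma_4$, the prefactors again
cancel. A nonsingular labeled cover can be written uniquely as $y\mapsto y^2$,
with the unramified markings at $1,-1,x,-x$. So the Hurwitz stack is birational
to the $x$-line. The class $\mathsf{W}^3_{0,6}(e_0,e_0,e_1,e_1,e_1,e_1)$ is the
pull-back of $\frac13[\mathrm{pt}]$ from $\oM_{0,4}$ under the map which
forgets the two ramification points. The cross-ratio of the other four points is
$$\Big(\frac{1-x}{1+x}\Big)^2\,,$$
a function of degree $2$. Therefore,
$$\int_{\oM_{0,4}}(\Sym^2\mathsf{W}^3)_{0,4}(\sigma_1,\sigma_1,\sigma_4,\sigma_4)
=\frac23=4\cdot\frac16\,,$$
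which is the second condition of \eqref{initial}. \qed

\begin{thebibliography}{99}

\bibitem{ACV} D. Abramovich, A. Corti, and A. Vistoli, {\em Twisted bundles and
admissible covers}, Comm. Algebra {\bf 31} (2003).

\bibitem{AGV} D. Abramovich, T. Graber, and A. Vistoli, {\em Gromov-Witten
theory of Deligne-Mumford stacks}, Amer. J. Math. {\bf 130} (2008).

\bibitem{AV} D. Abramovich and A. Vistoli, {\em Compactifying the space of
stable maps}, J. Amer. Math. Soc. {\bf 15} (2002).

\bibitem{ABPZ} H. Arg\"uz, P. Bousseau, R. Pandharipande, and D. Zvonkine,
{\em Gromov-Witten theory of complete intersections via nodal invariants},
J. Topol. {\bf 16} (2023).

\bibitem{Ban} P. Bantay, {\em Permutation orbifolds}, Nuclear Phys. B {\bf 633}
(2002).

\bibitem{Beh1} K. Behrend, {\em Gromov-Witten invariants in algebraic geometry},
Invent. Math. {\bf 127} (1997).

\bibitem{Beh2} K. Behrend, {\em The product formula for Gromov-Witten
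invariants}, J. Algebraic Geom. {\bf 8} (1999).

\bibitem{Cos} K. Costello, {\em Higher genus Gromov-Witten invariants as genus
zero invariants of symmetric products}, Ann. of Math. {\bf 164} (2006).

\bibitem{DMVV} R. Dijkgraaf, G. Moore, E. Verlinde, and H. Verlinde,
{\em Elliptic genera of symmetric products and second quantized strings},
Comm. Math. Phys. {\bf 185} (1997).

\bibitem{FP} C. Faber and R. Pandharipande, {\em Relative maps and tautological
classes}, J. Eur. Math. Soc. {\bf 7} (2005).

\bibitem{FG} B. Fantechi and L. G\"ottsche, {\em Orbifold cohomology for global
quotients}, Duke Math. J. {\bf 117} (2003).

\bibitem{GP} T. Graber and R. Pandharipande, {\em Constructions of
nontautological classes on moduli spaces of curves}, Michigan Math. J.
{\bf 51} (2003).

\bibitem{HM} J. Harris and D. Mumford, {\em On the Kodaira dimension of the
moduli space of curves}, Invent. Math. {\bf 67} (1982).

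\bibitem{HW} L. Herr and J. Wise, {\em Costello's pushforward formula: errata
and generalization}, Manuscripta Math. {\bf 171} (2023).

\bibitem{Jan} F. Janda, {\em Gromov-Witten theory of target curves and the
tautological ring}, arXiv:1308.6182.

\bibitem{JK} T. Jarvis and T. Kimura, {\em Orbifold quantum cohomology of the
classifying space of a finite group}, Contemp. Math. {\bf 310} (2002).

\bibitem{Kau} R. Kaufmann, {\em Second quantized Frobenius algebras},
Comm. Math. Phys. {\bf 248} (2004).

\bibitem{LS} M. Lehn and C. Sorger, {\em The cup product of Hilbert schemes for
K3 surfaces}, Invent. Math. {\bf 152} (2003).

\bibitem{Lian} C. Lian, {\em The $\mathcal{H}$-tautological ring},
Selecta Math. {\bf 27} (2021).

\bibitem{Man} C. Manolache, {\em Virtual pull-backs}, J. Algebraic Geom.
{\bf 21} (2012).

\bibitem{MR} D. Maulik and D. Ranganathan, {\em Gromov-Witten theory,
degenerations, and the tautological ring}, arXiv:2510.04779.

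\bibitem{Moc} S. Mochizuki, {\em The geometry of the compactification of the
Hurwitz scheme}, Publ. Res. Inst. Math. Sci. {\bf 31} (1995).

\bibitem{N1} D. Nesterov, {\em Gromov-Witten/Hurwitz wall-crossing},
arXiv:2208.00889.

\bibitem{N2} D. Nesterov, {\em On the Hilbert-Chow crepant resolution
conjecture}, arXiv:2601.03036.

\bibitem{OP} G. Oberdieck and A. Pixton, {\em Holomorphic anomaly equations and
the Igusa cusp form conjecture}, Invent. Math. {\bf 213} (2018).

\bibitem{PPZ} R. Pandharipande, A. Pixton, and D. Zvonkine, {\em Relations on
$\overline{\mathcal{M}}_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc.
{\bf 28} (2015).

\bibitem{PT} R. Pandharipande and H.-H. Tseng, {\em Higher genus Gromov-Witten
theory of $\mathsf{Hilb}^n(\mathbb{C}^2)$ and CohFTs associated to local
curves}, Forum Math. Pi {\bf 7} (2019).

\bibitem{SvZ} J. Schmitt and J. van Zelm, {\em Intersections of loci of
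admissible covers with tautological classes}, Selecta Math. {\bf 26} (2020).

\bibitem{Sil} R. Silversmith, {\em Gromov-Witten invariants of
$\mathrm{Sym}^d\,\mathbb{P}^r$}, Trans. Amer. Math. Soc. {\bf 376} (2023).

\bibitem{Tel} C. Teleman, {\em The structure of 2D semi-simple field theories},
Invent. Math. {\bf 188} (2012).

\bibitem{Ts} H.-H. Tseng, {\em On orbifold Gromov-Witten classes},
arXiv:2112.15313.

\end{thebibliography}

\end{document}
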